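\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}
\title[Free algebras of automorphic forms on the ball]
{A dimension bound for free algebras\\ of automorphic forms on the ball}
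\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Finite complex reflection groups have polynomial rings of invariants. Some lattices acting on complex balls of small dimension share this feature: their algebras of automorphic forms are free and their orbit spaces compactify to weighted projective spaces. We show that this happens only in bounded dimension. In fact, the canonical divisor of the compactified orbit space is big for every lattice in $\PU(n,1)$ once $n$ exceeds an absolute constant. The lattice may be cocompact or not, and arithmetic or not. The reason is that the density of its reflecting hyperplanes is exponentially small in $n$. We also rule out reflective automorphic forms with simple zeros in large dimension.
\end{abstract}

\maketitle

\section{Introduction}

We study the orbit spaces of lattices $\Gamma\leq\PU(n,1)$ acting on the complex ball $\BB^n$. The orbit space $X=\BB^n/\Gamma$ becomes a normal projective variety $X^*$ after finitely many cusps are added. When $\Gamma$ is torsion-free, the canonical divisor of $X^*$ is ample. Complex reflections in $\Gamma$ make the quotient map branch along their mirrors, and this branching can outweigh the curvature of the ball. The variety $X^*$ may then be Fano, and the algebra of automorphic forms may even be {\em free}, i.e., a polynomial ring. Examples appear in the work of Deligne and Mostow~\cite{DM}, Couwenberg, Heckman, and Looijenga~\cite{CHL}, and Wang and Williams~\cite{WW}, all in small dimension. Can this happen in arbitrarily large dimension? In particular, is $\PP^n$ a ball quotient for infinitely many $n$?

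Neighboring questions have negative answers. Vinberg~\cite{Vinberg} and Prokhorov~\cite{Prokhorov} proved that real hyperbolic reflection groups of finite covolume exist only in bounded dimension. Their proofs use the combinatorics of a chamber, and complex mirrors do not cut out chambers. Vinberg and Shvartsman~\cite{VS} bounded the dimension for free algebras attached to non-cocompact arithmetic subgroups of $\mathrm O(2,n)$. For the ball, a conjecture of Wang and Williams~\cite{WW} predicts that arithmetic groups have no free algebras in large dimension. Maeda~\cite{Maeda} estimated the branch divisor for unitary groups over imaginary quadratic fields. Maeda and Ohara~\cite{MO} then confirmed the prediction over imaginary quadratic fields of odd discriminant: there is no free algebra for $n>99$, or for $n>154$ over $\mathbb Q(\sqrt{-3})$. Both papers rest on formulas for the covolumes of arithmetic groups, and the groups they treat are never cocompact.

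We answer the question for all lattices.

\begin{theorem}\label{main}
There is an integer $n_0$ such that the following hold for every $n\geq n_0$ and every lattice $\Gamma\leq \PU(n,1)$.
\begin{itemize}
\item[(1)] The canonical divisor of $X^*$ is big.
\item[(2)] The variety $X^*$ is not Fano. In particular, it is neither $\PP^n$ nor a weighted projective space.
\item[(3)] No algebra of automorphic forms for $\Gamma$ is free.
\item[(4)] If $X$ is compact and smooth, then $X$ is of general type.
\end{itemize}
\end{theorem}

We do not compute $n_0$, so the bounds of~\cite{MO} remain the explicit ones for the groups treated there. The theorem comes from an estimate on the {\em mirror density} $\delta(\Gamma)$, the total volume of the mirrors in a finite manifold cover of $X$ divided by the volume of that cover.

\begin{theorem}\label{sparse}
There are absolute constants $C,c>0$ with $\delta(\Gamma)\leq Ce^{-cn}$ for every $n\geq 3$ and every lattice $\Gamma\leq\PU(n,1)$.
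\end{theorem}

The proof compares two rates of growth. A tube of fixed radius about a mirror has exponentially more volume than the mirror. But the mirrors passing near a point generate finite reflection groups in pairs. This restricts their angles, and there is room for only polynomially many mirrors with a prescribed finite set of angles. The first example below shows that Theorem~\ref{main} fails in small dimension. The second shows that some mirrors must be set aside before counting.

\begin{example}
Allcock, Carlson, and Toledo~\cite{ACT} identified the moduli space of stable cubic surfaces with the quotient of $\BB^4$ by $\PU(4,1;\ZZ[e^{2\pi i/3}])$. Here $X^*$ is the weighted projective space $\PP(1,2,3,4,5)$.
\end{example}

\begin{example}\label{crowded}
A dihedral reflection group of order $2m$ has $m$ mirrors through one point, and neighboring mirrors meet at angle $\pi/m$. Similarly, the stabilizer of a cusp may contain reflections about infinitely many parallel mirrors. Arbitrarily many of these pass near a point lying deep in the cusp. In both cases the normal vectors of the crowded mirrors lie in a single plane. Lemma~\ref{pencil} shows that mirrors can crowd together only in this way.
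\end{example}

The tools are classical. We use the lemma of Zassenhaus and Kazhdan--Margulis~\cite{Rag} and the polynomial method of Delsarte, Goethals, and Seidel~\cite{DGS}. We pass from volumes to pluricanonical forms by counting Taylor coefficients along the branch divisor, as do Gritsenko, Hulek, and Sankaran~\cite{GHS}, Ma~\cite{Ma}, and Maeda~\cite{Maeda}. Thick and thin parts were used for real hyperbolic reflection groups of fixed dimension by Fisher and Hurtado~\cite{FH} and Raimbault~\cite{Raimbault}.

\subsection*{Outline}
Section~\ref{setup} fixes notation and states the results we quote. In Section~\ref{thin}, we show that at least half of each mirror is uncrowded. We count mirrors and prove Theorem~\ref{sparse} in Section~\ref{count}. Section~\ref{forms} contains the proof of Theorem~\ref{main}, and Section~\ref{reflective} treats reflective automorphic forms.

\section{Complex hyperbolic lattices}\label{setup}

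Throughout, $n\geq 3$ and $\Gamma\leq \PU(n,1)$ is a discrete subgroup of finite covolume. A constant is {\em absolute} if it depends on neither $n$ nor $\Gamma$. See Goldman~\cite{Goldman} for the geometry of the ball.

\subsection*{The ball}
Give $V=\CC^{n+1}$ the Hermitian form $\ip xy=-x_0\bar y_0+x_1\bar y_1+\dots+x_n\bar y_n$. Let
$$\Omega=\{x\in V:\ip xx<0\}\quad\text{and}\quad \BB=\BB^n=\Omega/\CC^*.$$
We represent points of $\BB$ by vectors $p$ with $\ip pp=-1$, and we measure distance by $\cosh d(p,q)=|\ip pq|$. Each point $p$ determines a positive definite Hermitian norm on $V$,
$$|x|_p^2=\ip xx+2|\ip xp|^2,$$
which is the standard norm when $p=(1,0,\dots,0)$. Thus
\begin{equation}\label{CS}
|\ip xy|\leq |x|_p\,|y|_p\quad\text{for all } x,y\in V.
\end{equation}
We write $\|\cdot\|_p$ for the corresponding operator norm. Recall that the fixed space of any $a\in\U(V)$ is $\im(a-1)^\perp$.

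\subsection*{Reflections and mirrors}
A vector $e$ with $\ip ee=1$ defines a hyperplane $H=\{p\in\BB:\ip pe=0\}$, which is a ball of dimension $n-1$. We call $H$ a {\em mirror} with {\em root} $e$ if some nonidentity element of $\Gamma$ fixes $H$ pointwise. The pointwise stabilizer of $H$ is then cyclic of some order $m_H\geq2$, generated by the image of the reflection
$$\rho_H(x)=x+(\zeta-1)\ip xe\,e\quad\text{with }\zeta=\exp(2\pi i/m_H).$$
The mirrors form a locally finite family since $\Gamma$ acts properly discontinuously. Finitely many reflections $\rho_H$ always generate a discrete subgroup of $\U(V)$, as this subgroup maps into $\Gamma$ and has only finitely many determinants.

\subsection*{Volumes}
In the usual coordinates $|z|<1$ on $\BB$, let $\omega=-\frac{i}{2\pi}\partial\bar\partial\log(1-|z|^2)$. We measure volume on $\BB$ by
$$\omega^n=n!\,\pi^{-n}(1-|z|^2)^{-n-1}\cdot(\text{Lebesgue measure})$$
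and on each hyperplane by $\omega^{n-1}$. The {\em foot} of a point $p$ on a hyperplane $H$ with unit normal $e$ is the nearest point of $H$, namely
\begin{equation}\label{foot}
q=\frac{p-\ip pe\,e}{\sqrt{1+\sigma_H(p)}},\quad\text{where }\ \sigma_H(p)=|\ip pe|^2=\sinh^2d(p,H).
\end{equation}
For $H=\{z_n=0\}$, write $z=(z',u\sqrt{1-|z'|^2})$ with $|u|<1$. The foot of $z$ is $(z',0)$ and $1+\sigma_H=(1-|u|^2)^{-1}$. Substituting shows that the volume element of $\BB$ is the product
\begin{equation}\label{tube}
d\vol_H\cdot d\big((1+\sigma_H)^n\big)\cdot \frac{d\arg u}{2\pi}.
\end{equation}
So the points with $\sigma_H\leq s$ whose feet lie in a set $S\subset H$ have volume $((1+s)^n-1)\vol(S)$.

\subsection*{Mirror density}
Let $\widetilde\Gamma$ be the preimage of $\Gamma$ in $\SU(V)$. Using Selberg's lemma, fix a torsion-free normal subgroup $\Lambda$ of finite index in $\widetilde\Gamma$. It acts freely on $\BB$, and we set $Y=\BB/\Lambda$. Let $\Lambda_H$ be the stabilizer in $\Lambda$ of a mirror $H$, and let $\cH$ be a set of representatives for the $\Lambda$-orbits of mirrors of $\Gamma$. We define
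$$\delta_H=\frac{\vol(H/\Lambda_H)}{\vol(Y)}\quad\text{and}\quad \delta(\Gamma)=\sum_{H\in\cH}\delta_H .$$
The sum is unchanged when $\Lambda$ is replaced by a subgroup of finite index, so it depends only on $\Gamma$. We do not assume in advance that it is finite.

\subsection*{Automorphic forms}
For a subgroup $\Delta\leq\U(V)$ and a unitary character $\psi$ of $\Delta$, let $A_k(\Delta,\psi)$ be the space of holomorphic functions $F$ on $\Omega$ with
$$F(\lambda x)=\lambda^{-k}F(x)\quad\text{and}\quad F(\gamma x)=\psi(\gamma)F(x)\quad\text{for }\lambda\in\CC^*,\ \gamma\in\Delta.$$
These are the automorphic forms of {\em weight} $k\in\ZZ$. We omit $\psi$ when it is trivial. The space $A_{j(n+1)}(\Delta,\det^{-j})$ is the space of $\Delta$-invariant holomorphic $j$-canonical forms on $\BB$.

An {\em algebra of automorphic forms} for $\Gamma$ is an algebra $A(\Delta)=\bigoplus_{k\geq0}A_k(\Delta)$, where $\Delta\leq\U(V)$ has image $\Gamma$ and $\det(\Delta)$ is finite. The last condition holds for every arithmetic subgroup of $\U(V)$. The algebra is {\em free} if it is generated by algebraically independent homogeneous elements.

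The next theorem is due to Baily and Borel~\cite{BB} and Mumford~\cite{Mumford} for arithmetic groups and to Siu and Yau~\cite{SY} and Mok~\cite{Mok} in general; see also~\cite{DD}.

\begin{theorem}\label{compactify}
The quotient $X$ of\/ $\BB^N$ by a lattice, for $N\geq2$, has a normal projective compactification $X^*$ with $X^*\setminus X$ finite. Its formation commutes with quotients by finite groups. If the lattice is torsion-free, then $K_{X^*}$ is an ample $\mathbb Q$-Cartier divisor with $K_{X^*}^N=(N+1)^N\vol(X)$.
\end{theorem}

Pluricanonical forms on $Y$ extend to $Y^*$ by normality. Hence a Veronese subalgebra of $A(\Delta)$ is the ring of $\Gamma$-invariants in the section ring of an ample multiple of $K_{Y^*}$, and so
\begin{equation}\label{proj}
\Proj A(\Delta)=X^*.
\end{equation}
As usual, the Weil divisor $K_{X^*}$ is {\em big} if, for some $R\geq1$, the dimension of the space of $jR$-canonical forms on the smooth locus of $X^*$ is at least a positive multiple of $j^n$ for large $j$.

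\subsection*{The Zassenhaus lemma}
Every Lie group has a neighborhood $\mathcal U$ of the identity such that the elements of any discrete subgroup which lie in $\mathcal U$ are contained in a connected nilpotent Lie subgroup (see~\cite[Theorem~8.16]{Rag}). We use this only for $\U(3,1)$, which is why our constants are absolute.

\begin{lemma}\label{zass}
There is an absolute constant $\kappa>0$ with the following property. Suppose that $a,b\in\U(V)$ generate a discrete group, that $\im(a-1)+\im(b-1)$ has dimension at most $3$, and that $\|a-1\|_p\leq\kappa$ and $\|b-1\|_p\leq\kappa$ for some $p\in\BB$. Then
\begin{itemize}
\item[(1)] each of $a$ and $b$ preserves the generalized eigenspaces of the other, and
\item[(2)] every nonzero subspace preserved by $a$ and $b$ contains a common eigenvector.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a $4$-dimensional subspace $W$ containing $p$, $\im(a-1)$, and $\im(b-1)$. It has signature $(3,1)$ because it contains $p$, and both $a$ and $b$ fix $W^\perp$ pointwise. We may identify $\U(W)$ with $\U(3,1)$ so that $|\cdot|_p$ becomes the standard norm. For a suitable absolute $\kappa$, the elements $a$ and $b$ then lie in a connected nilpotent Lie subgroup of $\U(W)\leq \U(V)$. Under such a group, $V$ is a direct sum of invariant subspaces on each of which every group element has a single eigenvalue. This gives~(1). The group also preserves a complete flag by Lie's theorem, and intersecting this flag with the given subspace gives~(2).
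\end{proof}

\section{Crowded mirrors}\label{thin}

We first measure how close two mirrors come to coinciding near a point. Let $H\neq H'$ be mirrors with roots $e$ and $e'$, and write
$$e'=\ip{e'}e\,e+w'\quad\text{with } 0\neq w'\in e^\perp .$$
We call $w'$ the {\em offset} of $H'$ from $H$. It is determined by the two mirrors up to a scalar of modulus $1$. For $q\in H$,
\begin{equation}\label{offset}
\ip{w'}{w'}=1-|\ip e{e'}|^2\quad\text{and}\quad |w'|_q^2=\ip{w'}{w'}+2|\ip q{e'}|^2 .
\end{equation}
Since $|\ip q{e'}|\leq|w'|_q$ by~\eqref{CS}, only finitely many mirrors $H'$ have $|w'|_q$ below any given bound.

\begin{lemma}\label{pencil}
There is an absolute constant $\eta$ with $0<\eta<1/8$ and the following property. Let $q$ be a point of a mirror $H$. If two mirrors have offsets $w'$ and $w''$ from $H$ with $|w'|_q^2\leq2\eta$ and $|w''|_q^2\leq2\eta$, then $w'$ and $w''$ are proportional.
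\end{lemma}

\begin{proof}
Choose $\eta<1/8$ with $120\sqrt{2\eta}\leq\kappa$. Call the two mirrors $H'$ and $H''$. Let $\rho,\rho',\rho''$ be the reflections about $H,H',H''$, with nonidentity eigenvalues $\zeta,\zeta',\zeta''$, and set
$$a=\rho\rho'\rho^{-1}\rho'^{-1},\quad b=\rho\rho''\rho^{-1}\rho''^{-1},\quad \Pi'=\CC e+\CC w',\quad \Pi''=\CC e+\CC w''.$$

{\bf The commutators.}
Write $e'=\beta e+w'$. Then $3/4<|\beta|^2<5/4$ by~\eqref{CS} and~\eqref{offset}. A direct computation gives
$$a-1=(\zeta-1)(\zeta'-1)\,D\,\rho^{-1}\rho'^{-1},\quad\text{where }\ D(x)=\beta\ip x{w'}\,e-\bar\beta\ip xe\,w'.$$
Thus $\im(a-1)=\Pi'$. Since $|e|_q=1$ and $|e'|_q^2=|\beta|^2+|w'|_q^2<3/2$, we have $\|\rho^{-1}\|_q\leq3$, $\|\rho'^{-1}\|_q\leq4$, and $\|D\|_q\leq 2|\beta|\,|w'|_q$. Hence
$$\|a-1\|_q\leq120\,|w'|_q\leq\kappa.$$
Both $\rho$ and $\rho'$ preserve $\Pi'$, while $D(e)=-\bar\beta w'$ and $D(w')=\beta\ip{w'}{w'}e$. So $a-1$ is invertible on $\Pi'$ when $\ip{w'}{w'}\neq0$.

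We also note that $e$ is not an eigenvector of $a$. Otherwise,
$$f=\rho'^{-1}(e)=e+(\bar\zeta'-1)\bar\beta\,e'$$
would be an eigenvector of $\rho$, and hence proportional or orthogonal to $e$. It is not proportional to $e$ as $\beta\neq0$. And $\ip fe=1+(\bar\zeta'-1)|\beta|^2$ vanishes only when $\zeta'=-1$ and $|\beta|^2=1/2$.

The same statements hold for $b$ and $\Pi''$, so Lemma~\ref{zass} applies to $a$ and $b$. Now suppose that $w'$ and $w''$ are not proportional. Then $\Pi'\cap\Pi''=\CC e$.

{\bf A nonisotropic offset.}
Say $\ip{w'}{w'}\neq0$. As $a-1$ is invertible on its image $\Pi'$, this plane is the sum of the generalized eigenspaces of $a$ for eigenvalues other than $1$. By Lemma~\ref{zass}(1), $b$ preserves $\Pi'$. Then $(b-1)e$ lies in $\Pi'\cap\Pi''=\CC e$, so $e$ is an eigenvector of $b$, a contradiction. The case $\ip{w''}{w''}\neq0$ is symmetric.

{\bf Two isotropic offsets.}
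Say $\ip{w'}{w'}=\ip{w''}{w''}=0$. Then $a$ fixes $w'$, acts trivially on $V/\Pi'$, and has determinant $1$, so $a$ is unipotent. Likewise $b$ is unipotent. Independent isotropic vectors are never orthogonal in signature $(n,1)$, so the invariant subspace $\Pi'+\Pi''$ is nondegenerate. By Lemma~\ref{zass}(2), it contains a nonzero vector fixed by both $a$ and $b$. But such a vector is orthogonal to $\Pi'+\Pi''$, again a contradiction.
\end{proof}

\begin{definition}
A point $q$ of a mirror $H$ is {\em thick} in $H$ if $|w'|_q^2>\eta$ for the offset $w'$ of every other mirror from $H$. Otherwise $q$ is {\em thin} in $H$.
\end{definition}

Lemma~\ref{pencil} surrounds the thin points by disjoint collars of thick points. We compare their volumes next.

\begin{prop}\label{half}
For every mirror $H$, the thick points of $H/\Lambda_H$ have volume at least $\frac12\vol(H/\Lambda_H)$.
\end{prop}

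\begin{proof}
Consider a line $\ell\subset e^\perp$ containing an offset. The offsets in $\ell$ are multiples of one vector, and only finitely many mirrors have offsets of bounded norm. So $\ell$ contains a shortest offset $w$, unique up to a scalar of modulus $1$. Define a positive function on $H$ by
$$y_\ell(q)=|w|_q^2=\alpha+2|\ip qw|^2,\quad\text{where }\alpha=\ip ww .$$
The group $\Lambda_H$ permutes the functions $y_\ell$. The thin set is the union of the sets $\{y_\ell\leq\eta\}$, and the larger sets $\{y_\ell\leq2\eta\}$ are pairwise disjoint by Lemma~\ref{pencil}. In particular, each collar $\{\eta<y_\ell\leq2\eta\}$ consists of thick points.

Set $h=(y_\ell+\alpha)/2=\alpha+|\ip qw|^2$. Outside a set of measure zero, $H$ is foliated by the gradient lines of $y_\ell$, along which $h$ is positive and increases to infinity. We claim that the volume element of $H$ is
\begin{equation}\label{radial}
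h^{n-2}\,dh\cdot d\nu
\end{equation}
for a measure $\nu$ on the space of gradient lines. There are three cases.
\begin{itemize}
\item If $\alpha>0$, then $h=\alpha(1+\sigma)$, where $\sigma$ is the squared hyperbolic sine of the distance to the hyperplane $w^\perp$ of $H$. The claim is~\eqref{tube} in dimension $n-1$.
\item If $\alpha<0$, then $h=|\alpha|\sinh^2 r$, where $r$ is the distance to the point of $H$ spanned by $w$. A ball of radius $r$ in $H$ has volume $(\sinh^2r)^{n-1}$.
\item If $\alpha=0$, then $t=1/h$ is a horospherical height for the boundary point spanned by $w$. In horospherical coordinates, the volume element of $H$ is $t^{-n}dt$ times a Haar measure on the Heisenberg group.
\end{itemize}

Now move each point of $\{y_\ell\leq\eta\}$ along its gradient line until $y_\ell$ has increased by $\eta$. This map is defined almost everywhere, is injective, and takes values in the collar. By~\eqref{radial}, it does not decrease volume. Taken over all $\ell$, these maps form a $\Lambda_H$-equivariant injection of almost all of the thin set into the thick set. So in $H/\Lambda_H$ the thin set has no more volume than the thick set.
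\end{proof}

\section{How many mirrors pass near a point?}\label{count}

In this section we prove Theorem~\ref{sparse}. Fix the absolute constant
$$s=\eta/20 .$$
We say that a point $p\in\BB$ {\em sees} a mirror $H$ if $\sigma_H(p)\leq s$ and the foot of $p$ on $H$ is thick in $H$. This discards the crowded mirrors of Example~\ref{crowded}. The mirrors that remain meet at finitely many angles.

\begin{lemma}\label{angles}
There is a finite set $\cT\subset[0,1)$, independent of $n$ and $\Gamma$, such that $|\ip e{e'}|^2\in\cT$ whenever $e$ and $e'$ are roots of distinct mirrors seen by the same point.
\end{lemma}

\begin{proof}
Suppose $p$ sees $H$ and $H'$. Let $q$ be its foot on $H$, and let $w'$ be the offset of $H'$ from $H$. By~\eqref{CS}, $|\ip e{e'}|\leq|e|_p|e'|_p\leq1+2s$. So~\eqref{foot} gives
$$|\ip q{e'}|^2\leq s(2+2s)^2\leq5s=\eta/4 .$$
Since $q$ is thick, \eqref{offset} implies that
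\begin{equation}\label{definite}
\ip{w'}{w'}>\eta/2\quad\text{and}\quad |w'|_q^2\leq2\ip{w'}{w'} .
\end{equation}
Thus the plane $\Pi=\CC e+\CC e'$ is positive definite. The group $G$ generated by $\rho_H$ and $\rho_{H'}$ is a discrete subgroup of the compact group $\U(\Pi)$, so it is finite.

For $g\in G$ with $gH\neq H$, the root $ge$ lies in $\Pi$. The offset $w$ of $gH$ from $H$ is therefore a multiple of $w'$, and it too satisfies the second inequality of~\eqref{definite}. Using thickness again,
\begin{equation}\label{separated}
1-|\ip{ge}e|^2=\ip ww\geq\tfrac12|w|_q^2>\eta/2 .
\end{equation}

Identify $\PP(\Pi)$ with the round $2$-sphere, so that unit vectors $x,y$ give points at angle $\theta$ when $|\ip xy|^2=\cos^2(\theta/2)$. The group $G$ acts through a finite group of rotations. The distinct points $[e]$ and $[e']$ are poles of this group, i.e., each is fixed by a nontrivial rotation. We check that the angle $\theta$ between them lies in an absolute finite set.

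If the rotation group is cyclic, then $\theta=\pi$. If it is tetrahedral, octahedral, or icosahedral, there are only finitely many angles between poles. Suppose it is dihedral of order $2k$ with $k\geq2$. If $[e]$ or $[e']$ lies on the principal axis, then $\theta$ is $\pi/2$ or $\pi$. Otherwise both lie on the equator and $\theta$ is a multiple of $\pi/k$. In that case some element of $G$ moves $[e]$ through the angle $2\pi/k$. Then~\eqref{separated} gives $\sin^2(\pi/k)>\eta/2$, which bounds $k$ by an absolute constant.
\end{proof}

Let $d=|\cT|$. The argument of Delsarte, Goethals, and Seidel~\cite{DGS} for lines with few angles does not require a definite form, and we include it for completeness.

\begin{lemma}\label{polynomial}
No point of\/ $\BB$ sees more than $(n+1)^{2d}$ mirrors.
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_M$ be roots of distinct mirrors seen by one point. Define functions on $V$ by
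$$f_i(x)=\prod_{\tau\in\cT}\big(|\ip x{e_i}|^2-\tau\ip xx\big).$$
By Lemma~\ref{angles}, $f_i(e_j)=0$ for $i\neq j$, while $f_i(e_i)\neq0$. So the $f_i$ are linearly independent. They are polynomials of degree $d$ in $x$ and degree $d$ in $\bar x$, homogeneous in each, and these form a space of dimension at most $(n+1)^{2d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sparse}]
Integrate over $Y$ the number of mirrors seen by a point. The result is the sum over $H\in\cH$ of the volume, modulo $\Lambda_H$, of the set of points that see $H$. By~\eqref{tube} and Proposition~\ref{half}, that volume is at least $\frac12((1+s)^n-1)\vol(H/\Lambda_H)$. Lemma~\ref{polynomial} then gives
\begin{equation}\label{density}
\big((1+s)^n-1\big)\,\delta(\Gamma)\leq2(n+1)^{2d}.
\end{equation}
The theorem follows since $s$ and $d$ are absolute.
\end{proof}

\begin{remark}\label{finite}
In particular, each $H/\Lambda_H$ has finite volume. By the theorem of Kazhdan and Margulis (see~\cite[Chapter~XI]{Rag}), the covolumes of lattices in $\PU(n-1,1)$ have a positive lower bound for each $n$. Hence $\cH$ is finite.
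\end{remark}

The branching along a mirror depends on the order $m_H$, for which we have no bound. We therefore need a weighted form of Theorem~\ref{sparse}.

\begin{prop}\label{weighted}
There is an absolute constant $n_0$ such that for $n\geq n_0$,
$$\sum_{H\in\cH}\delta_H\Big(\big(1+\tfrac{m_H-1}{n}\big)^n-1\Big)<1 .$$
\end{prop}

\begin{proof}
Set $s_H=(m_H-1)/n$ and $\vartheta=(1+s/2)/(1+s)<1$. We use twice that $(x-1)/(y-1)\leq x/y$ for $1\leq x<y$.

{\bf Small orders.}
If $s_H\leq s/2$, then $(1+s_H)^n-1\leq\vartheta^n((1+s)^n-1)$. By~\eqref{density}, these mirrors contribute at most $2(n+1)^{2d}\vartheta^n$ to the sum.

{\bf Large orders.}
If $s_H>s/2$, then $m_H>ns/2$. At any point $p$ of the tube $T_H=\{\sigma_H\leq2s_H\}$,
$$\|\rho_H-1\|_p\leq\frac{2\pi}{m_H}\,|e|_p^2\leq\frac{2\pi}{m_H}(1+4s_H)\leq\frac{4\pi}{ns}+\frac{8\pi}n .$$
This is at most $\kappa$ once $n$ exceeds an absolute constant. If two such tubes $T_H$ and $T_{H'}$ meet, then $\rho_{H'}$ preserves the eigenline $\CC e$ of $\rho_H$ by Lemma~\ref{zass}(1). So either $H=H'$ or the roots are orthogonal. Hence no point lies in more than $n$ of these tubes, and integrating over $Y$ gives
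$$\sum_{H\in\cH,\ s_H>s/2}\delta_H\big((1+2s_H)^n-1\big)\leq n .$$
Since $(1+s_H)/(1+2s_H)\leq\vartheta$, these mirrors contribute at most $n\vartheta^n$.

The total is at most $(2(n+1)^{2d}+n)\vartheta^n$, which tends to $0$.
\end{proof}

\section{Automorphic forms vanishing on the mirrors}\label{forms}

We now turn Proposition~\ref{weighted} into pluricanonical forms. Taylor coefficients along a mirror are automorphic forms with varying characters, so we begin with a dimension estimate that is uniform in the character.

\begin{lemma}\label{dimension}
Let $N\geq2$. Suppose $\Delta\leq\U(N,1)$ acts freely and properly discontinuously on $\BB^N$ with quotient of finite volume $v$. Then
$$\dim A_k(\Delta,\psi)=(v+o(1))\,\frac{k^N}{N!}\quad\text{as }k\to\infty,$$
uniformly in the unitary character $\psi$.
\end{lemma}

\begin{proof}
By Theorem~\ref{compactify} and asymptotic Riemann--Roch, the formula holds for the spaces $A_{j(N+1)}(\Delta,\det^{-j})$ as $j$ runs through the multiples of a fixed positive integer.

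Fix $p\in\BB^N$. For $l>2N$, the Poincar\'e series
$$P(x)=\sum_{\gamma\in\Delta}\psi(\gamma)^{-1}\ip{\gamma x}p^{-l}$$
converges absolutely and locally uniformly, since a ball of radius $r$ has volume $\sinh^{2N}r$. It lies in $A_l(\Delta,\psi)$. At $x=p$, the term $\gamma=1$ has modulus $1$. The moduli of the other terms do not depend on $\psi$, and their sum tends to $0$ as $l\to\infty$ because $|\ip{\gamma p}p|>1$ for $\gamma\neq1$. So there is some $l_0$ with $A_l(\Delta,\psi)\neq0$ for all $l\geq l_0$ and all $\psi$.

Multiplication by a nonzero form thus embeds $A_k(\Delta,\psi)$ in $A_{k'}(\Delta,\psi')$ for any $\psi$ and $\psi'$ whenever $k'\geq k+l_0$. This traps $\dim A_k(\Delta,\psi)$ between the dimensions of two spaces from the first paragraph whose weights differ from $k$ by a bounded amount.
\end{proof}

\begin{prop}\label{jets}
Fix an integer $k\geq1$ and integers $\mu_H\geq0$ that are constant on $\Lambda$-orbits of mirrors. As $r\to\infty$, the forms in $A_{rk}(\Lambda)$ vanishing to order at least $r\mu_H$ along every mirror $H$ make up a space of dimension at least
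$$\vol(Y)\,\frac{r^n}{n!}\Big(k^n-\sum_{H\in\cH}\delta_H\big((k+\mu_H)^n-k^n\big)-o(1)\Big).$$
\end{prop}

\begin{proof}
It suffices to impose the conditions for $H$ in the finite set $\cH$. Expand $F\in A_{rk}(\Lambda)$ along a mirror $H$ with root $e$:
$$F(x+ze)=\sum_{j\geq0}F_j(x)\,z^j\quad\text{for }x\in\Omega\cap e^\perp\text{ and small }z\in\CC .$$
The group $\Lambda_H$ acts on $\CC e$ by a unitary character $\chi$. Comparing coefficients shows that $F_j$ lies in $A_{rk+j}(\Lambda_H,\chi^{-j})$, where $\Lambda_H$ is regarded as a subgroup of $\U(e^\perp)$. This group satisfies the hypotheses of Lemma~\ref{dimension} with $N=n-1$, by Remark~\ref{finite}. So the requirement that $F_j=0$ for all $j<r\mu_H$ imposes at most
$$\sum_{0\leq j<r\mu_H}\dim A_{rk+j}(\Lambda_H,\chi^{-j})=\vol(H/\Lambda_H)\,\frac{r^n}{n!}\big((k+\mu_H)^n-k^n+o(1)\big)$$
linear conditions. We subtract these from $\dim A_{rk}(\Lambda)$, which is also given by Lemma~\ref{dimension}.
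\end{proof}

We can now prove the theorem from the introduction, with $n_0$ as in Proposition~\ref{weighted}.

\begin{proof}[Proof of Theorem~\ref{main}]
For~(1), apply Proposition~\ref{jets} with $k=n$ and $\mu_H=m_H-1$. By Proposition~\ref{weighted}, for large $r$ there is a nonzero form in $A_{rn}(\Lambda)$ vanishing to order at least $r(m_H-1)$ along every mirror $H$. Let $F$ be the product of its translates under the finite group $\widetilde\Gamma/\Lambda$. Then for some $R\geq1$,
$$0\neq F\in A_{Rn}(\widetilde\Gamma)\quad\text{and}\quad \operatorname{ord}_HF\geq R(m_H-1)\ \text{ for every mirror }H.$$
After replacing $F$ by a power, we may assume by~\eqref{proj} that $\dim A_{jR}(\widetilde\Gamma)$ is asymptotic to a positive multiple of $j^n$.

For $E\in A_{jR}(\widetilde\Gamma)$, the product $EF^j$ has weight $jR(n+1)$. It is thus a $\Gamma$-invariant $jR$-canonical form on $\BB$, and it vanishes to order at least $jR(m_H-1)$ along each $H$. Outside a subset of codimension $2$, the map $\BB\to X$ is either a local isomorphism or has the local form
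$$(z_1,\dots,z_{n-1},z_n)\longmapsto(z_1,\dots,z_{n-1},z_n^{m_H}),$$
whose Jacobian vanishes to order $m_H-1$. So $EF^j$ descends to a holomorphic $jR$-canonical form on the smooth locus of $X^*$ minus a subset of codimension at least $2$. It extends over the whole smooth locus by Hartogs' theorem. As $E\mapsto EF^j$ is injective, $K_{X^*}$ is big.

Part~(2) follows, since a Fano variety has no nonzero pluricanonical form on its smooth locus and weighted projective spaces are Fano. If an algebra $A(\Delta)$ were free, then $X^*$ would be a weighted projective space by~\eqref{proj}, so~(2) implies~(3). Part~(4) is the special case of~(1) in which $X^*=X$ is smooth.
\end{proof}

\begin{remark}
By the Chevalley--Shephard--Todd theorem, $X$ is smooth exactly when every point stabilizer in $\Gamma$ is generated by reflections. When $X^*$ is singular, the forms constructed above need not extend to a resolution, and we make no claim about the Kodaira dimension of a resolution.
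\end{remark}

\section{Reflective automorphic forms}\label{reflective}

A nonzero form in $A_k(\widetilde\Gamma,\psi)$ with $k\geq1$ is {\em reflective} if all of its zeros lie on mirrors. In large dimension the mirrors are too sparse to carry the divisor of such a form unless some multiplicity is very large.

\begin{theorem}
Let $C$ and $c$ be as in Theorem~\ref{sparse}. Every reflective form of weight $k$ vanishes along some mirror to order at least $ke^{cn}/C$. In particular, once $e^{cn}>C$, no lattice in $\PU(n,1)$ has a reflective form with only simple zeros.
\end{theorem}

\begin{proof}
Suppose the reflective form $F$ has order $\mu_H$ along $H$, and fix an integer $l>k$. Any form in $A_{rl}(\Lambda)$ vanishing to order at least $r\mu_H$ along every mirror $H$ is the product of $F^r$ with a form in $A_{r(l-k)}(\Lambda,\psi^{-r})$. Letting $r\to\infty$ in Proposition~\ref{jets} and Lemma~\ref{dimension} gives
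$$l^n-\sum_{H\in\cH}\delta_H\big((l+\mu_H)^n-l^n\big)\leq(l-k)^n .$$
We cancel $l^n$, divide by $nl^{n-1}$, and let $l\to\infty$ to obtain
$$k\leq\sum_{H\in\cH}\delta_H\,\mu_H\leq Ce^{-cn}\max_{H\in\cH}\mu_H ,$$
as claimed.
\end{proof}

\end{document}
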